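\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,cite,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\EQ}{\mathbb E_{\mathbb Q}}
\newcommand{\sG}{\mathsf G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\dI}{\,\mathrm d}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Upper bound on the critical temperature\\ of a Fermi gas with contact attraction}
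\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider spin-$\frac12$ lattice fermions at positive density with an attractive contact interaction of small strength $U$. We prove that there is no superfluid order at temperatures $T\ge \exp(-c/\sqrt U)$. In this range the pair susceptibility is $O(\log(1/T))$, uniformly in the volume, and the self-energy is Lipschitz continuous with a small constant. The result holds in every dimension and for every regular Fermi surface. For the dilute gas in three dimensions it gives $T_c\le\exp(-c/\sqrt{k_F|a|})$, with $a$ the scattering length. In particular, the critical temperature is smaller than any power of the coupling. The proof uses no perturbation expansion.
\end{abstract}

\section{Introduction}

Two species of fermions that attract each other through forces of very short range are described by the formal Hamiltonian
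\begin{equation}\label{formal}
-\sum_i\Delta_{x_i}-\sum_j\Delta_{y_j}-U\sum_{i,j}\delta(x_i-y_j)\,,
\end{equation}
which is the basic model of a cold atomic Fermi gas \cite{Zw}. Moser and Seiringer \cite{MS17,MS} treated the case in which the second species consists of one particle, possibly of a different mass. They proved stability above a critical mass, and showed that this particle lowers the energy of the Fermi sea by an amount that is bounded uniformly in the volume.

When both species have positive density, the main question is whether and when pairs condense. For Fermi momentum $k_F$ and a small negative scattering length $a$, the predicted critical temperature is \cite{BCS,GMB}
\begin{equation}\label{bcs}
T_c\approx{\rm const.}\ k_F^2\, e^{-\pi/(2k_F|a|)}\,.
\end{equation}
Thus the gas should remain a normal Fermi liquid down to temperatures smaller than any power of the coupling. Within the BCS approximation, \eqref{bcs} is a theorem \cite{HS}. For the many-body problem, the energy of the dilute repulsive gas is known to second order \cite{GHNS}, but an expansion of the energy to finite order cannot resolve a scale like \eqref{bcs}.

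In two dimensions, renormalization group methods control the normal state for $|U|\log(1/T)\ll1$ if the Fermi curve is strictly convex \cite{DR,BGM}, and for $|U|\log^2(1/T)\ll1$ on the half-filled square lattice \cite{AMR}; see also \cite{Sal}. In three dimensions the sector method used there breaks down. The part of the expansion that needs no renormalization was bounded in \cite{DMR}. To our knowledge, complete results for a system with a Fermi surface in $d\ge3$ have required $T$ to exceed a power of $|U|$, as in \cite{PS}. For bosons, upper bounds on $T_c$ follow from the Feynman--Kac formula \cite{SU,NNSS}, but this argument does not apply to fermions.

In this paper we study the standard lattice regularization of \eqref{formal} \cite{WC}, that is, the attractive Hubbard model. We show that it is in the normal state whenever $U\log^2(1/T)\ll 1$, in any dimension and without assumptions on curvature or nesting of the Fermi surface. The result falls short of \eqref{bcs} in two respects. The exponent is $1/\sqrt U$ instead of $1/U$. Moreover, the lattice spacing may be small compared to the particle distance, but it has to stay large compared to $|a|$.

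The proof starts from the auxiliary field representation \cite{BSS}, whose weight is positive for the same reason that underlies spin reflection positivity \cite{Lieb}. Rayudu, Misawa, Zhao and Takahashi recently proved a Lee--Yang theorem for this model \cite{RMZT}. We use a multivariate statement of the same kind, which follows from the classical ideas in \cite{HL,LS}, to derive correlation inequalities. These are combined with stochastic localization \cite{Eldan,BBD}, in which the auxiliary field is revealed gradually. We stop each coordinate separately, a device familiar from \cite{LM}. A different use of stochastic calculus for the Hubbard model appears in \cite{Leh}.

\subsection{The lattice model}

Let $\Lambda=(\Z/L\Z)^d$, and let $|\cdot|$ denote the distance on $\Lambda$ or on the dual torus. Let $e(k)$ be a real and even trigonometric polynomial, and set $\xi(k)=e(k)-\mu$. For $U\ge0$ we consider
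\begin{equation}\label{H}
H=\sum_{k}\xi(k)\big(\hat c^*_{k\up}\hat c_{k\up}+\hat c^*_{k\dn}\hat c_{k\dn}\big)-U\sum_{r\in\Lambda}n_{r\up}n_{r\dn}
\end{equation}
on the fermionic Fock space. We call $\mu$ \emph{regular} if $\nabla e(k)\neq0$ whenever $e(k)=\mu$.

The Gibbs state at $\beta=1/T$ is denoted by $\ev{\cdot}_\beta$, and $A(\tau)=e^{\tau H}Ae^{-\tau H}$. The pair operators are $P_r=c_{r\dn}c_{r\up}$ and $P=\sum_rP_r$. Superfluid order means that $L^{-2d}\ev{P^*P}_\beta$ does not tend to zero as $L\to\infty$ \cite{Yang}. For $p=(k,\omega)$ with $\omega\in\pi T(2\Z+1)$, the propagator and the self-energy are defined by
\begin{equation}
\hat G(p)=\int_0^\beta e^{i\omega\tau}\ev{\hat c_{k\up}(\tau)\hat c^*_{k\up}}_\beta\dI\tau=\frac1{\xi(k)-i\omega+\Sigma(p)}\,.
\end{equation}

We recall the spectral representation. The map $A\mapsto[A,H]$ is self-adjoint for the inner product $\ev{A^*B+BA^*}_\beta$. If $m_k$ is the spectral measure of the unit vector $\hat c_{k\up}$, then $\hat G(p)=\int(E-i\omega)^{-1}\dI m_k(E)$. In particular $\hat G(p)\ne0$. The vector $[\hat c_{k\up},H]-\xi(k)\hat c_{k\up}$ is the Fourier transform of $-Un_{r\dn}c_{r\up}$, so $\int(E-\xi(k))^2\dI m_k\le U^2$. Hence
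\begin{equation}\label{KL}
|\hat G(p)|\le\frac1{|\omega|}\,,\qquad \big|(\xi(k)-i\omega)\hat G(p)-1\big|\le\frac U{|\omega|}\,.
\end{equation}

\emph{Notation.} We fix an exponent $\gamma\ge d+1$. We write $x\lesssim y$ if $x\le Cy$ with $C$ depending only on $d$, $e$, $\gamma$ and a bound on $|\mu|$. We set $|p-p'|=|k-k'|+|\omega-\omega'|$.

\section{Main results}

\begin{theorem}\label{thm:main}
Let $I$ be a compact set of regular values of $\mu$. There are $c,C>0$, depending only on $d,e,\gamma$ and $I$, such that the following holds. Let $\mu\in I$, $L\ge\beta\ge2$ and
\begin{equation}
U(\log\beta)^2\le c\,,
\end{equation}
and set $\ell=\log\beta$. Then
\begin{equation}\label{main1}
\sum_{r\in\Lambda}\Big(1+\frac{|r|}\beta\Big)^\gamma\int_0^\beta\ev{P_r(\tau)P_0^*}_\beta\dI\tau\le C\ell\,,\qquad
\sum_{r\in\Lambda}\ev{P_r^*P_0}_\beta\le C\sqrt\ell\,,
\end{equation}
where all summands are non-negative. Moreover, for $|\omega|,|\omega'|\le1$,
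\begin{equation}\label{main2}
|\Sigma(p)|\le CU\ell\,,\qquad|\Sigma(p)-\Sigma(p')|\le CU\ell\,|p-p'|\,.
\end{equation}
\end{theorem}

By \eqref{main1} there is no superfluid order for $e^{-\sqrt{c/U}}\le T\le 1/2$. If the Fermi surface is not empty, the first bound has the order of the Cooper logarithm of the ideal gas. Since $U\ell\lesssim\sqrt U$, \eqref{main2} says that the propagator has the form expected of a Fermi liquid, with a slightly deformed Fermi surface and a quasi-particle weight close to one.

The constants can be made uniform at low density.

\begin{theorem}\label{thm:dilute}
Let $d=3$ and $e(k)=\sum_{i=1}^3(2-2\cos k_i)$. There are $c,C>0$, depending only on $\gamma$, such that \eqref{main1} and \eqref{main2} hold with $\ell=1+\sqrt\mu\log\beta$ whenever $0<\mu\le1$, $L\ge\beta\ge2$ and
\begin{equation}
U\le c\mu^{3/2}\,,\qquad U\sqrt\mu\,(\log\beta)^2\le c\,.
\end{equation}
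\end{theorem}

Here $k_F=\sqrt\mu$ and $a=-(8\pi)^{-1}U(1+O(U))$ in units of the lattice spacing \cite{WC}. Theorem \ref{thm:dilute} thus excludes superfluidity down to $T=\exp(-c'/\sqrt{k_F|a|})$ with a universal $c'$. The ratio of the range of the interaction to the particle distance can be as small as a constant times $(k_F|a|)^{1/4}$.

We record two consequences of Theorem \ref{thm:main}.

\begin{corollary}\label{cor:gs}
Let $\mu$ be regular. There is $c>0$ such that, for $0<U\le c$, all normalized ground states $\Psi_L$ of $H$ satisfy
$\limsup_{L\to\infty}L^{-2d}\|P\Psi_L\|^2\le e^{-c/\sqrt U}$.
\end{corollary}

\begin{corollary}\label{cor:neel}
The repulsive Hubbard model on the cubic lattice $\Z^3$, with nearest neighbor hopping and at half filling, has no N\'eel order for $e^{-c/\sqrt U}\le T\le1/2$.
\end{corollary}

Corollary \ref{cor:gs} is proved in the appendix. For Corollary \ref{cor:neel}, take $L$ even and substitute $c_{r\dn}\to(-1)^{r_1+r_2+r_3}c^*_{r\dn}$. This maps the repulsive model to \eqref{H} with $e(k)=-2\sum_i\cos k_i$ and $\mu=-U/2$, and the staggered spin lowering operator to $P$. The critical values of $e$ are $\pm2$ and $\pm6$, so Theorem \ref{thm:main} and spin rotation invariance give the claim.

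\subsection{Proof outline}

In Section \ref{sec:aux} we write the propagator as the mean of a random Green's function $\sG$, and the pair correlation as its second moment. The task is then to show that the variance of $\sG$ is small. We prove that the response of the first two moments of $\sG$ to a local change of the field is bounded by products of pair correlations. We also derive a rough bound on the variance, which loses a power of $\beta$.

In Section \ref{sec:fluct} we assume that the pair susceptibility is at most $K/2$, and reveal the field by independent Brownian motions. A point is frozen as soon as its conditional susceptibility reaches $K$. The relative variance produced in this process is at most $UK$. A given point is frozen with probability at most $2e^{-c/(UK)}$, and the rough bound controls what is left.

In Section \ref{sec:proof} a Ward identity turns the variance bound into the Lipschitz bound on $\Sigma$. This in turn bounds the susceptibility by $K/4$ for a suitable $K$ of order $\ell$. Continuity in $U$ then removes the assumption.

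\section{Properties of the auxiliary field representation}\label{sec:aux}

\subsection{Definition}

Let $\Omega$ be a finite set and $D$ a real matrix on $\Omega$. For $V\in\R^\Omega$ and $t\in(0,\infty)^\Omega$, let $\sigma$ be the diagonal matrix with entries $\sigma_z=V_z+\sqrt{t_z}\,\eta_z$, where the $\eta_z$ are independent standard Gaussians. We define
\[
\Phi=\det(D+\sigma)\,,\quad \sG=(D+\sigma)^{-1}\,,\quad Z=\E\,\Phi^2\,,\quad \ev{F}=Z^{-1}\E[\Phi^2F]\,.
\]
Note that $Z\ge\prod_zt_z>0$. For real vectors $f,g$ we write $\sG_{fg}=(f,\sG g)$ and $\Phi_{fg}=\Phi\,\sG_{fg}$, and we identify a point $x$ with the vector $\delta_x$. Both $\Phi$ and $\Phi_{fg}$ are polynomials that are affine in each $\sigma_z$. By Cramer's rule, $\Phi_{fz}$ and $\Phi_{zg}$ do not depend on $\sigma_z$. Our basic objects are the following functions of $(V,t)$:
\begin{equation}
G(f,g)=\ev{\sG_{fg}}\,,\qquad S(f,g)=\ev{\sG_{fg}^2}\,,\qquad \nu(f,g)=S(f,g)-G(f,g)^2\,.
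\end{equation}

For the Hamiltonian \eqref{H} we choose $n\in\mathbb N$, $\theta=\beta/n$, $\Omega=\Lambda\times\{0,\dots,n-1\}$ and
\begin{equation}
D=e^{\theta h}\mathsf T-1\,.
\end{equation}
Here $h$ is the real symmetric matrix on $\Lambda$ with symbol $\xi$, and $(\mathsf Tf)(r,j)=f(r,j+1)$ with $f(r,n)=-f(r,0)$. We denote by $\bar G$ and $\bar S$ the values of $G$ and $S$ at $V=0$, $t_z=\theta U$. For $U=0$ we simply set $\sigma=0$.

\begin{lemma}\label{lem:trotter}
As $n\to\infty$ with $L$, $\beta$ and $U$ fixed, we have, uniformly in $1\le j\le n-1$,
\[
\bar G((r,j),0)=\ev{c_{r\up}(\theta j)c^*_{0\up}}_\beta+o(1)\,,\qquad
\bar S((r,j),0)=\ev{P_r(\theta j)P_0^*}_\beta+o(1)\,.
\]
For $j=0$ the limits are $-\ev{c^*_{0\up}c_{r\up}}_\beta$ and $\ev{P_0^*P_r}_\beta$, respectively.
\end{lemma}

\begin{proof}
This is the representation of \cite{BSS}. Let $B_j=e^{-\theta h}(1-\sigma_{(\cdot,j)})$, and let $\Gamma$ denote second quantization for one spin component. The equation $(D+\sigma)f=g$ is the recursion $f(\cdot,j+1)=B_jf(\cdot,j)+e^{-\theta h}g(\cdot,j)$. Solving it gives
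\[
\Phi=\kappa\det(1+B_{n-1}\cdots B_0)=\kappa\Tr\Gamma(B_{n-1})\cdots\Gamma(B_0)
\]
with $\kappa\neq0$ independent of $\sigma$. It also shows that $\Phi_{(r,j),0}$ is $\kappa$ times the same trace with $c_r$ inserted to the right of $\Gamma(1-\sigma_{(\cdot,j)})$ and $c_0^*$ inserted to the left of $\Gamma(1-\sigma_{(\cdot,0)})$, with a minus sign if $j=0$. A product of two such traces is a trace over both spin components. Since
\[
\E\,(1-\sigma_zn_{r\up})(1-\sigma_zn_{r\dn})=1+\theta Un_{r\up}n_{r\dn}\,,
\]
the claim follows from the Lie product formula.
\end{proof}

The matrices $D$ and $\bar G$ commute with $\mathsf T$ and with spatial translations. They are therefore diagonal in the basis $e_p(r,j)=|\Omega|^{-1/2}e^{ik\cdot r-i\omega\theta j}$, and $D$ has the eigenvalues $D(p)=e^{\theta(\xi(k)-i\omega)}-1$. We denote the eigenvalues of $\theta\bar G$ by $\hat G_n(p)$. Lemma \ref{lem:trotter} shows that $\hat G_n(p)\to\hat G(p)$. Since $0\le\ev{\hat c_{k\up}(\tau)\hat c_{k\up}^*}_\beta\le1$, it also shows that
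\begin{equation}\label{apriori}
\|\theta\bar G\|\le2\beta\,,\qquad\bar S(z,z)\le2\qquad\text{for large $n$.}
\end{equation}

\subsection{Correlation inequalities}

In this subsection $D$ is an arbitrary real matrix.

\begin{lemma}\label{lem:stable}
For $v_1,v_2\in\R^{2|\Omega|}$, the polynomial
\[
\mathcal P(a,b,s)=\E\det\left[\begin{pmatrix}\diag a&D+\sigma\\(D+\sigma)^{\rm t}&\diag b\end{pmatrix}+s_1v_1v_1^{\rm t}+s_2v_2v_2^{\rm t}\right]
\]
does not vanish if $\Im a_z>0$ and $\Im b_z>0$ for all $z$, and $\Im s_1,\Im s_2\ge0$.
\end{lemma}

\begin{proof}
For $\sigma=V$ the matrix has positive definite imaginary part, so it is invertible. The determinant is affine in each $a_z$ and $b_z$. It is quadratic in $\sigma_z$, and the leading coefficient is $-\partial_{a_z}\partial_{b_z}\det$. Averaging over $\sigma_z$ therefore amounts to applying $1-t_z\partial_{a_z}\partial_{b_z}$.

This operator preserves the absence of zeros \cite{LS}. Indeed, fix the other variables and consider the resulting function $F(a,b)$ of $a=a_z$ and $b=b_z$. If $\partial_a\partial_bF=0$ there is nothing to prove. Otherwise $F=\kappa[(a+a_0)(b+b_0)+\kappa']$ with $\kappa\ne0$. We have $\Im a_0\ge0$, since otherwise $F$ would have a zero with $a$ near $-a_0$ and $\Im b$ large. Hence $F(a,b)-t_z\kappa=F(a,b-t_z/(a+a_0))\neq0$.
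\end{proof}

\begin{prop}\label{prop:corr}
For real vectors $f,g$ and $w\in\Omega$,
\begin{align}
|\partial_{V_w}G(f,g)|^2&\le S(f,w)S(w,g)\,,\label{c1}\\
|\partial_{V_w}S(f,g)|^2&\le4S(f,g)S(f,w)S(w,g)\,,\label{c2}\\
Z^{-1}\E(\partial_{\sigma_w}\Phi_{fg})^2&\le2S(f,g)S(w,w)+2S(f,w)S(w,g)\,.\label{c3}
\end{align}
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:stable} with $v_1=(g,f)$ and $v_2=(\lambda\delta_w,\pm\lambda^{-1}\delta_w)$, where $\lambda>0$. We have
\[
\frac{\mathcal P(0,0,s)}{\mathcal P(0,0,0)}=\big\langle(1+2s_1\sG_{fg})(1\pm2s_2\sG_{ww})-s_1s_2(\lambda\sG_{fw}\pm\lambda^{-1}\sG_{wg})^2\big\rangle\,.
\]
By Hurwitz's theorem this has no zeros with $\Im s_1,\Im s_2>0$. A real polynomial $1+\alpha_1s_1+\alpha_2s_2+\alpha_{12}s_1s_2$ with this property satisfies $\alpha_{12}\le\alpha_1\alpha_2$, as one sees by solving for $s_2$. Hence
\[
\pm\Big(4\ev{\sG_{fg}\sG_{ww}}-4\ev{\sG_{fg}}\ev{\sG_{ww}}-2\ev{\sG_{fw}\sG_{wg}}\Big)\le\lambda^2S(f,w)+\lambda^{-2}S(w,g)\,.
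\]
The bracket equals $2\partial_{V_w}G(f,g)$, since $\partial_{\sigma_w}\Phi=\Phi\sG_{ww}$ and $\partial_{\sigma_w}\sG_{fg}=-\sG_{fw}\sG_{wg}$. Optimizing over $\lambda$ gives \eqref{c1}.

Let $Z_1=\E\,\Phi\Phi_{fg}$, $Z_2=\E\,\Phi_{fg}^2$ and $M=(\E\,\Phi_{fw}^2\ \E\,\Phi_{wg}^2)^{1/2}$, and denote $\partial_{V_w}$ by a prime. For $y\in\R$, replacing $D$ by $D+y\,gf^{\rm t}$ changes $\Phi$ to $\Phi+y\Phi_{fg}$ and leaves $\Phi_{fg}$, $\Phi_{fw}$ and $\Phi_{wg}$ unchanged. For this matrix, \eqref{c1} reads
\[
\big|(ZZ_1'-Z'Z_1)+y(ZZ_2'-Z'Z_2)+y^2(Z_1Z_2'-Z_1'Z_2)\big|\le M(Z+2yZ_1+y^2Z_2)\,.
\]
Taking the odd part in $y$ gives $|y||ZZ_2'-Z'Z_2|\le M(Z+y^2Z_2)$. Optimizing over $y$ we find
\begin{equation}\label{wr}
|ZZ_2'-Z'Z_2|\le2M\sqrt{ZZ_2}\,,
\end{equation}
which is \eqref{c2}.

Finally we replace $V_w$ by $V_w+y$. Then $M$ is unchanged, while $Z$ and $Z_2$ become quadratic polynomials in $y$ with leading coefficients $A=\E\,\Phi_{ww}^2$ and $A_2=\E(\partial_{\sigma_w}\Phi_{fg})^2$. The odd part in $y$ of $ZZ_2'-Z'Z_2$ is $2y(ZA_2-AZ_2)$. Hence \eqref{wr} at $\pm y$ and the Cauchy--Schwarz inequality give
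\[
|y|\,|ZA_2-AZ_2|\le M\sqrt{(Z+Ay^2)(Z_2+A_2y^2)}\,.
\]
Optimizing over $y$ yields $|ZA_2-AZ_2|\le M(\sqrt{ZA_2}+\sqrt{AZ_2})$. Thus $\sqrt{ZA_2}\le\sqrt{AZ_2}+M$, which implies \eqref{c3}.
\end{proof}

\subsection{A rough bound on the variance}

For $x,y\in\Omega$ let $|x-y|$ be the distance of their spatial components. Given $R\ge1$ we set
\[
\rho(x,y)=\big(1+|x-y|/R\big)^\gamma\,,\qquad S^\rho(x,y)=\rho(x,y)S(x,y)\,.
\]
We will use the bounds
\begin{equation}\label{rho}
\rho(x,y)\le\rho(x,z)\rho(z,y)\,,\quad \rho(x,y)\le2^\gamma\max\{\rho(x,z),\rho(z,y)\}\,,\quad\theta\sum_y\frac1{\rho(x,y)}\lesssim\beta R^d\,.
\end{equation}

\begin{lemma}\label{lem:rough}
Let $N_x=\sum_wt_wS(w,w)/\rho(x,w)$. Then
\[
\rho(x,y)\nu(x,y)\lesssim(1+N_x+N_y)\sum_zt_zS^\rho(x,z)S^\rho(z,y)+\sum_{z,w}t_zt_wS^\rho(x,z)S^\rho(z,w)S^\rho(w,y)\,.
\]
\end{lemma}

\begin{proof}
Let a tilde refer to an independent copy of $\sigma$. The resolvent identity gives
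\[
\Phi_{xy}\tilde\Phi-\Phi\tilde\Phi_{xy}=\sum_z\sqrt{t_z}\,(\tilde\eta_z-\eta_z)\,u_z\,,\qquad u_z=\Phi_{xz}\tilde\Phi_{zy}\,.
\]
The second moment of the left side is $2Z^2\nu(x,y)$. The function $u_z$ is affine in each $\eta_w$ and $\tilde\eta_w$, and depends on neither $\eta_z$ nor $\tilde\eta_z$.

We expand in the orthonormal monomials $\eta^A\tilde\eta^B$ with $A,B\subseteq\Omega$, and denote the coefficients of $u_z$ by $u_z(A,B)$. The coefficients of $\sum_z\sqrt{t_z}\eta_zu_z$ satisfy
\[
\Big(\sum_{z\in A}\sqrt{t_z}\,u_z(A\setminus\{z\},B)\Big)^2\le\Big(\sum_{w\in A}\alpha_w\Big)\sum_{z\in A}\frac{t_z}{\alpha_z}u_z(A\setminus\{z\},B)^2
\]
for any $\alpha_w>0$. Summing over $A$ and $B$ we obtain
\[
\E\Big(\sum_z\sqrt{t_z}\eta_zu_z\Big)^2\le\sum_zt_z\E u_z^2+\sum_{z,w}\frac{\alpha_w}{\alpha_z}t_zt_w\,\E(\partial_{\sigma_w}u_z)^2\,,
\]
and likewise for $\tilde\eta$. By independence and \eqref{c3},
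\begin{align*}
\nu(x,y)\lesssim{}&\sum_zt_zS(x,z)S(z,y)\Big(1+\frac1{\alpha_z}\sum_w\alpha_wt_wS(w,w)\Big)\\
&+\sum_{z,w}\frac{\alpha_w}{\alpha_z}t_zt_w\big(S(x,w)S(w,z)S(z,y)+S(x,z)S(z,w)S(w,y)\big)\,.
\end{align*}
We choose $\alpha_w=\rho(x,w)^{-1}+\rho(w,y)^{-1}\le2$. Then $\sum_w\alpha_wt_wS(w,w)=N_x+N_y$. By \eqref{rho} we also have $\rho(x,y)/\alpha_z\le2^\gamma\rho(x,z)\rho(z,y)$, and the claim follows.
\end{proof}

\section{A bound on the fluctuations}\label{sec:fluct}

We define the weighted row and column sums
\[
X_z=\theta\sum_yS^\rho(z,y)\,,\qquad Y_z=\theta\sum_xS^\rho(x,z)\,.
\]
At $V=0$, $t=\theta U$ they all have the same value, which we call $\cX_n$. In the following proposition $\ev{\cdot}$ refers to this point.

\begin{prop}\label{prop:var}
Let $K\ge1$, $\beta\ge2$ and $0<\ve:=UK\le1/8$. Assume that $\cX_n\le K/2$ and that \eqref{apriori} holds. Then
\begin{equation}\label{var1}
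\cX_n\le\theta\sum_y\rho(0,y)\bar G(0,y)^2+\ve\cX_n+\cE\,,
\end{equation}
and for all $f\in\mathbb C^\Omega$
\begin{equation}\label{var2}
\big\langle\|\theta(\sG-\bar G)f\|^2\big\rangle\le2\ve\|\theta\bar Gf\|^2+\cE\|f\|^2\,.
\end{equation}
The bound \eqref{var2} also holds for the transposed matrices. The error term satisfies $\cE\lesssim K^3(\beta R^d)^{3/2}e^{-c_0/\ve}$ with a universal constant $c_0>0$.
\end{prop}

\begin{proof}
\emph{Step 1. The process.} Let $(W_z)_{z\in\Omega}$ be independent standard Brownian motions. For $0\le u\le u_*:=1-e^{-1/\ve}$ we set
\[
V_z(u)=\sqrt{\theta U}\,W_z(u\wedge u_z)\,,\qquad t_z(u)=\theta U(1-u\wedge u_z)\,.
\]
Here $u_z$ is the first time at which $\max\{X_z,Y_z\}$, evaluated at $(V(u),t(u))$, reaches $K$. These finitely many stopping times are defined inductively in the order in which they occur. We call $z$ \emph{active} as long as $u<u_z$. Note that $t_z(u)>0$ at all times.

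For a polynomial $F$, the function $(V,t)\mapsto\E F(\sigma)$ is a polynomial that satisfies $\partial_{t_z}=\frac12\partial_{V_z}^2$ for each $z$. It is therefore a martingale along the process. This applies to $Z$, $ZG(f,g)$ and $ZS(f,g)$. Let $\mathbb Q$ be the measure with density $Z(u_*)/Z(0)$. Under $\mathbb Q$, both $G(f,g)$ and $S(f,g)$ are continuous martingales, starting at $\bar G(f,g)$ and $\bar S(f,g)$. The quadratic variation of any such martingale $F$ grows at the rate
\begin{equation}\label{qv}
\theta U\sum_{w\ \rm active}(\partial_{V_w}F)^2\,.
\end{equation}
Since $G^2\le S$, the martingale $G(f,g)$ is square integrable. Writing $\nu_*$ for $\nu$ at time $u_*$, we obtain from \eqref{c1}
\begin{equation}\label{split}
\bar S(f,y)-\bar G(f,y)^2\le\theta U\int_0^{u_*}\EQ\sum_{w\ \rm active}S(f,w)S(w,y)\dI u+\EQ\,\nu_*(f,y)\,.
\end{equation}

The construction is invariant under translations of $\Omega$ in space and time, since the signs produced by $\mathsf T$ drop out of $Z$, $S$ and $\nu$. We will use this in the form $\EQ\sum_wF(0,w)=\EQ\sum_wF(w,0)$ for translation covariant $F$.

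\emph{Step 2. Few points are frozen.} By \eqref{c2}, \eqref{rho} and the Cauchy--Schwarz inequality,
\[
|\partial_{V_w}X_z|^2\le4S^\rho(z,w)X_zX_w\,,\qquad|\partial_{V_w}Y_z|^2\le4S^\rho(w,z)Y_zY_w\,.
\]
For active $w$ we have $X_w,Y_w\le K$. Hence the rate \eqref{qv} is at most $4\ve X_z^2$ for $X_z$, and at most $4\ve Y_z^2$ for $Y_z$, whether or not $z$ itself is active. It\^o's formula gives
\begin{equation}\label{mom}
\EQ X_z^m\le(K/2)^me^{2m^2\ve}\,,\qquad\EQ Y_z^m\le(K/2)^me^{2m^2\ve}\qquad(m\ge1)
\end{equation}
at all times. Doob's inequality with $m=(\log2)/(4\ve)$ shows that
\[
\mathbb Q(u_z\le u_*)\le2e^{-(\log2)^2/(8\ve)}\,.
\]
Let $q_z=t_z(u_*)/(\theta U)\in(0,1]$ be the fraction of the variance that is left at the end. It equals $e^{-1/\ve}$ unless $z$ has been frozen. Thus
\begin{equation}\label{qbar}
\bar q:=\EQ\,q_z\le3e^{-(\log2)^2/(8\ve)}\,.
\end{equation}

\emph{Step 3. The remaining variance.} In this step all quantities are evaluated at time $u_*$. We estimate
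\[
\mathcal R=\theta\sum_y\rho(0,y)\,\EQ\,\nu_*(0,y)\,.
\]
Let $N_*\ge1$. If $N_0,N_y\le N_*$ we apply Lemma \ref{lem:rough}, and otherwise we use $\nu\le S$. With $U\le1$, $q_w\le1$ and translation invariance this gives
\[
\mathcal R\lesssim\EQ\big[(X_0+Y_0)1_{N_0>N_*}\big]+N_*\,\EQ[q_0X_0Y_0]+\EQ\Big[q_0Y_0\,\theta\sum_wS^\rho(0,w)X_w\Big]\,.
\]
Since $S(w,w)$ is a martingale, \eqref{apriori} and \eqref{rho} imply $\EQ N_0\lesssim\beta R^d$. By Markov's inequality and \eqref{mom}, the first term is $\lesssim K(\beta R^d/N_*)^{1/2}$. The second term is $\lesssim N_*K^2\bar q^{1/2}$. For the third we apply the Cauchy--Schwarz inequality to the sum and the expectation together. This bounds it by
\[
\big(\EQ[q_0^2Y_0^2X_0]\big)^{1/2}\big(\EQ[Y_0X_0^2]\big)^{1/2}\lesssim K^3\bar q^{1/4}\,.
\]
The choice $N_*=\bar q^{-1/8}$ yields
\begin{equation}\label{res}
\mathcal R\lesssim K^3(\beta R^d)^{1/2}\,\bar q^{1/16}\,.
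\end{equation}

\emph{Step 4. Conclusion.} We take $f=\delta_0$ in \eqref{split}, multiply by $\theta\rho(0,y)$ and sum over $y$. By \eqref{rho}, and since $X_w\le K$ for active $w$, the first term on the right contributes at most $UK\int_0^{u_*}\EQ X_0\dI u\le\ve\cX_n$. The second contributes $\mathcal R$. This proves \eqref{var1}.

Now let $f$ be real, and set $v(f)=\ev{\|(\sG-\bar G)^{\rm t}f\|^2}$. Summing \eqref{split} over $y$ gives, in the same way,
\[
v(f)\le\ve\big(v(f)+\|\bar G^{\rm t}f\|^2\big)+\sum_y\EQ\,\nu_*(f,y)\,.
\]
Let $\kappa(x,y)=(\EQ\,\nu_*(x,y))^{1/2}$. Minkowski's inequality gives $(\EQ\,\nu_*(f,y))^{1/2}\le\sum_x|f(x)|\kappa(x,y)$. Since $\kappa$ is translation invariant, Young's inequality and \eqref{rho} imply
\[
\theta^2\sum_y\EQ\,\nu_*(f,y)\le\|f\|^2\Big(\theta\sum_y\kappa(0,y)\Big)^2\lesssim\beta R^d\,\mathcal R\,\|f\|^2\,.
\]
With \eqref{qbar} and \eqref{res} this is \eqref{var2} for the transposed matrices. Exchanging rows and columns gives \eqref{var2} itself. Since $\sG$ is real, the bound extends to complex $f$.
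\end{proof}

\begin{remark*}
The error term $\cE$ is the only reason for the condition $U\log^2\beta\ll1$. It would be absent if the inequality $\nu(f,g)\le\sum_zt_zS(f,z)S(z,g)$ held in general. The proof below would then give $T_c\le e^{-c/U}$. We have not been able to prove this inequality.
\end{remark*}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:dilute}}\label{sec:proof}

\subsection{The pair bubble}

We first estimate
\begin{equation}\label{bubble}
\cB=\frac T{L^d}\sum_p|\hat G(p)|^2=\lim_{n\to\infty}\theta\sum_y\bar G(0,y)^2\,.
\end{equation}
The second equality follows from Lemma \ref{lem:trotter} and Parseval's identity.

\begin{lemma}\label{lem:bubble}
In the setting of Theorem \ref{thm:main} there are $A,\ve_0>0$, depending only on $d$, $e$ and $I$, with the following property. If $L\ge\beta\ge2$ and
\begin{equation}\label{lip}
|\Sigma(k,\omega)|\le\ve_0\,,\qquad|\Sigma(k,\omega)-\Sigma(k',\omega)|\le\ve_0|k-k'|\qquad\text{for }|\omega|\le1\,,
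\end{equation}
then $\cB\le A\ell$. In the setting of Theorem \ref{thm:dilute} the same holds with $\ve_0=\mu/4$ and a universal $A$.
\end{lemma}

\begin{proof}
By \eqref{KL}, the frequencies $|\omega|>1$ contribute $O(1)$. For fixed $|\omega|\le1$, let $\mathcal N(\lambda)$ be the fraction of momenta with $|\xi(k)+\Re\Sigma(k,\omega)|\le\lambda$. Using \eqref{KL} again,
\begin{equation}\label{layer}
L^{-d}\sum_k|\hat G(k,\omega)|^2\le2\int_{|\omega|}^\infty\mathcal N(\lambda)\lambda^{-3}\dI\lambda\,.
\end{equation}
Only $\lambda\ge\pi T\ge1/L$ occurs here.

In the first case there are $\lambda_0,v>0$ such that the set $\{k:{\rm dist}(e(k),I)\le2\lambda_0\}$ is covered by finitely many cubes, on each of which $|\partial_ie|\ge v$ for some $i$. Let $\ve_0=\min\{\lambda_0,v/2\}$ and $\lambda\le\lambda_0$. Then all momenta counted by $\mathcal N(\lambda)$ lie in these cubes. Two of them that lie in the same cube and differ only in the corresponding coordinate satisfy $\frac v2|k-k'|\le2\lambda$. Hence $\mathcal N(\lambda)\le C(\lambda+1/L)\le2C\lambda$. For $\lambda>\lambda_0$ a bound of this form is trivial. Thus \eqref{layer} is $O(1/|\omega|)$, and summing over $\omega$ gives $\cB=O(\log\beta)$.

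In the second case, let first $\lambda\le\mu/4$. The momenta counted satisfy $\mu/2\le e(k)\le3\mu/2$. Hence $|k_j|\le\min\{2\sqrt\mu,\pi/2\}$ for all $j$, and $|k_i|\ge\sqrt{\mu/6}$ for some $i$. On the interval $\sqrt{\mu/6}\le\pm k_i\le\pi/2$ we have $|\partial_ie|\ge\sqrt\mu/2\ge2\ve_0$. The argument above therefore gives
\[
\mathcal N(\lambda)\lesssim(\sqrt\mu+1/L)^2(\lambda/\sqrt\mu+1/L)\lesssim\sqrt\mu\,\lambda\,.
\]
For $\lambda>\mu/4$ the momenta counted satisfy $e(k)\le6\lambda$, so $\mathcal N(\lambda)\lesssim\lambda^{3/2}$. Thus \eqref{layer} is $\lesssim\sqrt\mu/|\omega|+|\omega|^{-1/2}$, and $\cB\lesssim1+\sqrt\mu\log\beta$.
\end{proof}

We may assume $A\ge2$. We now fix
\[
K=16A\ell\,,\qquad R=C_1\beta\,,\qquad\ve=UK\,,
\]
where $C_1\ge1$ is chosen in Subsection \ref{ss:decay}. The hypotheses of either theorem imply that
\begin{equation}\label{small}
\ve\le c_1\min\{\ve_0,1/\log\beta\}\,,
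\end{equation}
where $c_1$ can be made as small as we like by decreasing $c$. For Theorem \ref{thm:dilute} this follows from $U\sqrt\mu\log\beta\le c\mu$ and $U\log\beta\le c$, both of which are obtained by multiplying the two assumptions. Since $K\lesssim A\beta$, the error term in Proposition \ref{prop:var} satisfies $\cE\le\ve\le1/8$ for $c_1$ small enough.

Let
\[
\cX=\lim_{n\to\infty}\cX_n=\sum_r\big(1+|r|/R\big)^\gamma\int_0^\beta\ev{P_r(\tau)P_0^*}_\beta\dI\tau\,.
\]
In the next two subsections we assume that either $\cX<K/2$ or $U=0$. In both cases \eqref{var1} and \eqref{var2} hold for large $n$ with $\cE\le\ve$; for $U=0$ they are trivial. We will use that any multiplication operator $\varphi$ commutes with $\sigma$, so that
\begin{equation}\label{ward}
\sG\varphi-\varphi\sG=\sG[\varphi,D]\sG\,.
\end{equation}

\subsection{The self-energy}

Fix $p$ and $p'$, and let $\varphi=e_p/e_{p'}$. Then $[\varphi,D]e_{p'}=(D(p')-D(p))e_p$ and $\|[\varphi,D]\|\lesssim\theta|p-p'|$. We take the matrix element of \eqref{ward} between $e_p$ and $e_{p'}$, write $\sG=\bar G+(\sG-\bar G)$, and average. The terms linear in $\sG-\bar G$ drop out, and the quadratic term is bounded with \eqref{var2}. The result is
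\[
\Big|\hat G_n(p)-\hat G_n(p')-\frac{D(p')-D(p)}\theta\hat G_n(p)\hat G_n(p')\Big|\lesssim\ve|p-p'|\big(1+|\hat G_n(p)|\big)\big(1+|\hat G_n(p')|\big)\,.
\]
Letting $n\to\infty$ and dividing by $|\hat G(p)\hat G(p')|$ gives
\begin{equation}\label{sig}
|\Sigma(p)-\Sigma(p')|\lesssim\ve|p-p'|\big(1+|\hat G(p)|^{-1}\big)\big(1+|\hat G(p')|^{-1}\big)\,.
\end{equation}

Let $|\omega|\le1$, and choose $p'=(k,\omega')$ with $1\le\omega'\le1+2\pi T$. By \eqref{KL} we have $|\Sigma(p')|\lesssim U\le\ve$. Hence \eqref{sig} gives $|\Sigma(p)|\lesssim\ve(1+|\Sigma(p)|)$, and so $|\Sigma(p)|\lesssim\ve$ for $c_1$ small. In particular $|\hat G(p)|^{-1}\lesssim1$. Inserting this into \eqref{sig}, we conclude that
\begin{equation}\label{sig2}
|\Sigma(p)|\lesssim\ve\,,\qquad|\Sigma(p)-\Sigma(p')|\lesssim\ve|p-p'|\qquad\text{for }|\omega|,|\omega'|\le1\,.
\end{equation}
By \eqref{small} this implies \eqref{lip}, and Lemma \ref{lem:bubble} gives $\cB\le A\ell$.

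\subsection{Decay of the propagator}\label{ss:decay}

Next we take $\varphi(y)=\rho(0,y)^{1/2}$, which commutes with $\mathsf T$. Since $h$ has finite range, $\|\varphi h\varphi^{-1}-h\|\lesssim1/R$. For small $\theta$ it follows that
\[
\|[\varphi,D]^{\rm t}\varphi^{-1}\|=\|D^{\rm t}-\varphi D^{\rm t}\varphi^{-1}\|\lesssim\theta/R\,.
\]
By \eqref{apriori} and \eqref{var2} we have $\ev{\|\theta\sG f\|^2}\lesssim\beta^2\|f\|^2$. The matrix element of \eqref{ward} between $\delta_0$ and $f$ therefore satisfies
\[
\Big|\sum_y\bar G(0,y)(\varphi(y)-1)f(y)\Big|\lesssim\frac\theta R\ev{\|\varphi\,\sG^{\rm t}\delta_0\|^2}^{1/2}\ev{\|\sG f\|^2}^{1/2}\lesssim\frac\beta R\Big(\frac{\cX_n}\theta\Big)^{1/2}\|f\|\,.
\]
We take the supremum over $f$, and fix $C_1$ so large that
\[
\theta\sum_y\rho(0,y)\bar G(0,y)^2\le2\theta\sum_y\bar G(0,y)^2+\frac14\cX_n\,.
\]
This choice depends only on $d$, $e$, $\gamma$ and the bound on $|\mu|$. Combining the last inequality with \eqref{var1} and \eqref{bubble} gives $\cX\le2\cB+\frac38\cX+\frac18$. Hence
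\begin{equation}\label{improve}
\cX\le4A\ell=K/4\,.
\end{equation}

\subsection{Conclusion}

Fix $L$, $\beta$ and $\mu$, and replace $U$ by $U'\in[0,U]$. Condition \eqref{small} remains valid, and $\cX$ is a continuous function of $U'$. We have shown that \eqref{improve} holds at $U'=0$, and that it holds whenever $\cX<K/2$. It therefore holds on all of $[0,U]$. This proves the first bound in \eqref{main1}, and \eqref{sig2} proves \eqref{main2}. The summands in \eqref{main1} are non-negative by Lemma \ref{lem:trotter}.

It remains to bound the equal time correlation. Let $\chi=L^{-d}\int_0^\beta\ev{P(\tau)P^*}_\beta\dI\tau\le\cX$. We use the standard inequality (see \cite{DLS})
\[
\ev{P^*P+PP^*}_\beta\le2T\chi L^d+\big(\chi L^d\ev{[P^*,[H,P]]}_\beta\big)^{1/2}\,,
\]
which follows from $x\coth x\le1+|x|$ and the Cauchy--Schwarz inequality in an eigenbasis of $H$. The double commutator is a sum of $O(L^d)$ bounded local terms. Since $T\sqrt\ell\lesssim1$, we obtain the second bound in \eqref{main1}. Both theorems are proved. \hfill\qed

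\appendix
\section{Ground states}

Here we prove Corollary \ref{cor:gs}. Let $O=P+P^*$ and $\mathcal Z(J)=\Tr e^{-\beta(H-JO)}$. We first show that
\begin{equation}\label{gauss}
\mathcal Z(J)\le\mathcal Z(0)\,e^{\beta L^d\chi J^2}\qquad(J\in\R)\,.
\end{equation}
This is a Gaussian bound of the kind that Newman derived from the Lee--Yang property \cite{New}; compare also \cite{RMZT}.

Let $\mathsf A=D+\sigma$ with $V=0$ and $t=\theta U$, and consider $F(\lambda)=\E\det(\lambda^2+\mathsf A\mathsf A^{\rm t})$. By Lemma \ref{lem:stable} with $a_z=b_z=i\lambda$ and $s=0$, this even polynomial has no zeros with $\Re\lambda>0$. Hence, for real $\lambda$,
\[
\frac{F(\lambda)}{F(0)}=\prod_i\Big(1+\frac{\lambda^2}{\lambda_i^2}\Big)\le\exp\Big(\lambda^2\sum_{x,y}\bar S(x,y)\Big)\,,
\]
where the $\lambda_i$ are real and we have identified $\sum_i\lambda_i^{-2}$ with the coefficient of $\lambda^2$.

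By the Cauchy--Binet formula, the coefficient of $\lambda^{2m}$ in $\det(\lambda^2+\mathsf A\mathsf A^{\rm t})$ is the sum of the squares of the minors of $\mathsf A$ with $m$ rows and $m$ columns deleted. By Wick's theorem each such square is the trace over both spins from Lemma \ref{lem:trotter}, with $P^*_r$ inserted at the deleted rows and $P_r$ at the deleted columns. Thus $F(\lambda)$ is proportional to
\[
\Tr\Big[e^{-\theta H_0}\prod_r(1+\lambda P_r^*)\prod_r(1+\theta Un_{r\up}n_{r\dn})\prod_r(1+\lambda P_r)\Big]^n\,,
\]
where $H_0$ is \eqref{H} with $U=0$. Taking $\lambda=\theta J$ and $n\to\infty$ gives \eqref{gauss}.

Let $\Psi$ be a normalized ground state with energy $E_0$. Since $P^*P$ conserves the particle number, it suffices to consider $\Psi$ with a definite particle number. Let $m=L^{-d}\|O\Psi\|\ge L^{-d}\|P\Psi\|$, and assume $m>0$. As in \cite{KT}, we use the trial state $(\Psi+O\Psi/\|O\Psi\|)/\sqrt2$. In this state the expectation of $O$ is $mL^d$, and that of $H$ is
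\[
E_0+\frac{(\Psi,[O,[H,O]]\Psi)}{4\|O\Psi\|^2}\le E_0+\frac C{m^2L^d}\,.
\]
This gives a lower bound on $\mathcal Z(J)$. Comparing it with \eqref{gauss} and with $\mathcal Z(0)\le4^{L^d}e^{-\beta E_0}$, we find
\[
Jm\le T\log4+\chi J^2+\frac C{m^2L^{2d}}\,.
\]
We choose $\log\beta=\sqrt{c/U}$ with $c$ from Theorem \ref{thm:main}, so that $\chi\le C\log\beta$, and we take $J^2=T/\log\beta$. Then $\limsup_{L\to\infty}m^2\le C'T\log\beta$. This implies the corollary after decreasing $c$. \hfill\qed

\end{document}
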